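# Sum-of-Squares Is Not Optimal for Certifying Non-Negative Principal Component Analysis

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bandeira, Kunisky, and Wein (2020) showed that the basic semidefinite relaxation of non-negative PCA, applied to an $n\times n$ GOE matrix, asymptotically certifies only the spectral bound $2$. They asked about higher-degree sum-of-squares (SOS) relaxations, and about the role of the inequality constraints. We prove that SOS is not the best efficient certificate for this problem. Its value at degree $D$ is at least $2-D^{12}n^{-1/6}\log n$, even when all products of the constraints are used. A deterministic polynomial-time algorithm certifies $2-n^{-2/13}/(2\log n)$, and so beats SOS of degree $n^{\Omega(1)}$. If the coordinates must also avoid one interval, the gap becomes constant: polynomial time certifies an arbitrarily small constant, while SOS of degree $n^{\Omega(1)}$ cannot refute the value $2-\varepsilon$. Our pseudoexpectations come from true distributions on infeasible points, in which rare large spikes hide the violated constraints. We also give low-degree evidence that the exponent $2/13$ is optimal.

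## 1 Introduction

Principal component analysis (PCA) under side constraints is a standard test case for comparing statistical and computational limits. In *non-negative PCA*, studied by Montanari and Richard [MR15], we are given a symmetric matrix $W$ and consider
$$\lambda^+(W):=\max\{x^\top Wx:\ \|x\|=1,\ x\ge0\}.$$
We draw $W$ from the Gaussian orthogonal ensemble $\mathsf{GOE}(n)$, with off-diagonal variance $1/n$ and eigenvalues $\lambda_1\ge\dots\ge\lambda_n$. Then $\lambda^+(W)\to\sqrt2$ [MR15], while $\lambda_1\to2$. An algorithm *certifies* a bound $b$ if its output is at least $\lambda^+(W)$ for every $W$, and at most $b$ with high probability for $W\sim\mathsf{GOE}(n)$.

Bandeira, Kunisky, and Wein [BKW20] proved that
$$\mathsf{SDP}(W):=\max\{\langle W,X\rangle:\ X\succeq0,\ X\ge0,\ \operatorname{Tr}X=1\}$$
tends to $2$, although it looks tight in small experiments. They proposed studying the sum-of-squares hierarchy next, and noted that its inequality constraints can be formulated in several ways. We use the strong (Schmüdgen) form, which includes all products of constraints. For $D\ge2$, let $\mathsf{SOS}_D(W)$ be the maximum of $\tilde{\mathbb E}[x^\top Wx]$ over linear functionals on polynomials of degree at most $D$ such that, whenever the degrees permit,
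$$\tilde{\mathbb E}[1]=1,\qquad \tilde{\mathbb E}\big[(\|x\|^2-1)f\big]=0,\qquad \tilde{\mathbb E}\Big[f^2\prod_{i\in S}x_i\Big]\ge0\quad(S\subseteq[n]).$$

Lower bounds on such quantities are commonly read as evidence against all efficient algorithms, because SOS is believed to be optimal for a wide range of noisy random problems [RSS18]. This leads to two questions.

1. Is the SOS hierarchy the best efficient certificate for $\lambda^+(W)$?

The answer is *no*. We give a polynomial-time certificate $c(W)$ such that, with high probability and for all $2\le D\le n^{1/1000}$,
$$\lambda^+(W)\le c(W)\le 2-\frac{n^{-2/13}}{2\log n}<2-D^{12}n^{-1/6}\log n\le\mathsf{SOS}_D(W).$$
The last inequality implies the conjecture of [BKW20] that constant degree does not improve on $2$ in the limit. The algorithm gains its advantage by deleting the few largest coordinates of a vector, a step that is not polynomial. For a closely related constraint set, the same mechanism produces a gap of constant size.

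2. How far below $2$ can a polynomial-time certificate go?

We give evidence from the low-degree method that the answer is $n^{-2/13+o(1)}$, as achieved by our algorithm.

The familiar random problems on which polynomial time beats SOS rely on exact or nearly exact algebraic structure. Examples are linear equations over $\mathbb F_2$ [Gri01] and essentially noiseless problems solved by lattice reduction [ZSWB22]. It is also classical that SOS can converge slowly on particular instances in fixed dimension [Ste96]. The closest result to ours is that of Kothari, Lin, and Manohar [KLM26]. They strongly refute random linear systems in time $2^{O(n/\log n)}$, in a regime where SOS needs degree $\Omega(n)$. Our separation is between polynomial time and degree $n^{\Omega(1)}$, and the algorithm uses only norm estimates.

On the lower bound side, SOS is known not to beat the spectral bound for the analogous problem on the hypercube, at degree 4 [MRX20, KB21] and at degree $n^{\Omega(1)}$ [GJJ+20]. The latter proof uses pseudo-calibration and graph matrices. Ours uses neither.

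Our lower bounds concern SOS in the original variables, and do not cover relaxations with auxiliary variables such as indicators of the large coordinates. For $\lambda^+$ itself we bound the value of the relaxation, which is the quantity considered in [BKW20]. The constant-gap result also allows the objective to be imposed as a constraint.

### 1.1 Organization

Section 2 proves the SOS lower bound and Section 3 gives the algorithm. Section 4 proves the constant-gap separation. Section 5 gives the low-degree evidence. Section 6 compares the finite-size behavior of the different certificates.

### 1.2 Notation and standard estimates

We write $a\lesssim b$ if $a\le Cb$ for an absolute constant $C$, and $\operatorname{off}(M):=\max_{i\ne j}|M_{ij}|$. Squares of vectors are taken entrywise. We use three facts.

**(F1)** With high probability, every $\lambda_j$ is within $n^{-0.6}$ of the corresponding semicircle quantile [EYY12]. The distance of this quantile from $2$ is of order $(j/n)^{2/3}$.

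**(F2)** The eigenvector matrix $O$ of $W$ can be taken Haar distributed and independent of the eigenvalues. Let $M=O\Lambda O^\top$, where $\Lambda$ is diagonal and determined by the eigenvalues, and let $\bar M=M-\frac{\operatorname{Tr}M}{n}I$. With high probability, all entries of $\bar M$, and also $\mathbf 1^\top\bar M\mathbf 1/n$, are $O(\|M\|_F\log n/n)$. Indeed, for a fixed unit vector $e$, the vector $O^\top e$ is a normalized Gaussian. Bernstein's inequality then bounds $e^\top\bar Me$, and polarization and a union bound give the rest.

**(F3)** Consider symmetric matrices of dimension at most $n^2$. For fixed $M_i$, independent uniform signs $\epsilon_i$, and independent random $T_i\succeq0$, we have [Tro16, Sections 4 and 5]
$$\mathbb E\Big\|\sum\epsilon_iM_i\Big\|\lesssim\sqrt{\log n}\,\Big\|\sum M_i^2\Big\|^{1/2},\qquad \mathbb E\Big\|\sum T_i\Big\|\lesssim\Big\|\sum\mathbb ET_i\Big\|+\log n\cdot\mathbb E\max_i\|T_i\|.$$

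## 2 Lower Bound on Sum-of-Squares

**Theorem 2.1.** *For $W\sim\mathsf{GOE}(n)$, with high probability, $\mathsf{SOS}_D(W)\ge2-D^{12}n^{-1/6}\log n$ for all $D\ge2$.*

We deduce this from a deterministic statement. Put $N:=n-1$ and $\ell:=4D$.

**Theorem 2.2.** *Let $W$ be any symmetric $n\times n$ matrix, let $L=\lambda_1I-W$, and let $L'$ be the upper left $N\times N$ block of $L$. Let $\Sigma\succeq0$ be an $N\times N$ matrix with unit diagonal and $\operatorname{off}(\Sigma)\le\mu$, where $\mu\ge n^{-2/5}$. Then*
$$\lambda_1-\mathsf{SOS}_D(W)\lesssim\frac{\langle L',\Sigma\rangle}{n}+\|L\|\,D^{12}(n\mu^4)^{1/3}.$$

The witness is a Gaussian vector with covariance $\Sigma$, plus a small positive offset, plus rare large spikes. About half of its coordinates are typically negative. Even so, for any $D$ coordinates there is another distribution with the same low moments under which those coordinates are non-negative.

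Write $z\equiv z'$ if two random vectors have the same moments through degree $\ell$. If $z$ is an affine function of independent blocks, then replacing each block by an equivalent one gives an equivalent vector. Let $b_1,\dots,b_N$ be the columns of $\Sigma$. We need three tools.

The first moves a distribution to the sphere. For $z\in\mathbb R^N$ and $t=\|z\|^2$, set
$$\omega(z)=1+6t+t^2,\qquad \Phi(z)=\frac{\big(4(1+t)z,\ (1-t)^2\big)}{\omega(z)}\in\mathbb R^n.$$
Since $16t(1+t)^2+(1-t)^4=\omega^2$, the vector $\Phi(z)$ has norm one. Its first $N$ coordinates have the signs of those of $z$, and its last coordinate is non-negative. Along each ray, $\Phi$ is Lipschitz and equals $(z,0)$ at radius one. Hence
$$\|\Phi(z)-(z,0)\|\lesssim\big|\|z\|-1\big|.\tag{1}$$

**Lemma 2.3.** *For a random vector $z$ with finite moments, define*
$$\tilde{\mathbb E}f:=\frac{\mathbb E[\omega(z)^Df(\Phi(z))]}{\mathbb E[\omega(z)^D]}.\tag{2}$$
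*If $\deg f\le D$ and $f(\Phi(z'))\ge0$ almost surely for some $z'\equiv z$, then $\tilde{\mathbb E}f\ge0$. In particular, $\tilde{\mathbb E}$ is feasible for $\mathsf{SOS}_D$ if every $S\subseteq[N]$ with $|S|\le D$ admits some $z^S\equiv z$ whose coordinates in $S$ are non-negative.*

*Proof.* The function $\omega^D\cdot(f\circ\Phi)$ is a polynomial in $z$ of degree at most $\ell$, so we may replace $z$ by $z'$ in the numerator of (2). ∎

The second tool separates the Gaussian randomness at the coordinates in $S$.

**Lemma 2.4.** *Let $g\sim\mathcal N(0,\Sigma)$, where $\Sigma$ has unit diagonal and $\operatorname{off}(\Sigma)\le\mu\le1/(2D)$. Let $|S|\le D$ and $\theta=(1+D\mu)^{-1/2}$. Then*
$$g\equiv g'+\sum_{i\in S}(\theta\gamma_i+\chi_i)b_i,$$
*where $g'$, $\chi$ and the $\gamma_i$ are independent, $g'$ has the law of $g$ given $g_S=0$, the $\gamma_i$ are standard Gaussian, and $\|\chi\|\le\ell^{3/2}\sqrt\mu$ almost surely.*

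*Proof.* Gaussian regression gives $g=g'+\sum_{i\in S}c_ib_i$ with $c\sim\mathcal N(0,\Sigma_{SS}^{-1})$ independent of $g'$. The eigenvalues of $\Sigma_{SS}$ lie in $[1-D\mu,1+D\mu]$. So $\Sigma_{SS}^{-1}=\theta^2I+Q^2$ for a symmetric $Q$ with $\|Q\|^2\le3D\mu$, and $c$ has the law of $\theta\gamma+Q\gamma'$ for independent standard Gaussian vectors $\gamma,\gamma'$.

Replace each entry of $\gamma'$ by a variable distributed according to the Gauss–Hermite quadrature rule with $\ell$ nodes. This preserves moments through degree $\ell$, and the nodes lie in $[-2\sqrt\ell,2\sqrt\ell]$. Then $\chi=Q\gamma'$ has norm at most $\sqrt{3D\mu}\cdot2\sqrt{\ell D}\le\ell^{3/2}\sqrt\mu$. ∎

The third tool says that a rare, widely spread component of a mixture can absorb a change in its main component. Let $U$ be uniform on the parallelogram
$$\mathcal R=\{(\alpha_1,\alpha_1+\alpha_2):\alpha_1,\alpha_2\in[0,1]\}.$$
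Write $[Y]$ for the law of $Y$. For random vectors in $\mathbb R^2$, define
$$\Delta(Y,Y')=\sum_{i+j\le\ell}\frac{(4\ell^2)^{i+j}}{i!\,j!}\,\Big|\mathbb E[Y_1^iY_2^j]-\mathbb E[(Y_1')^i(Y_2')^j]\Big|.$$

**Lemma 2.5.** *Let $q\in(0,1)$ and let $E$ be independent of $U$. Suppose that $\Delta(Y,Y')\le2^{-8}\ell^{-4}q$ and $\Delta(E,0)\le2^{-8}\ell^{-4}$. Then there is a random vector $U'$ with values in $\mathcal R$ such that*
$$(1-q)[Y]+q[U+E]\ \equiv\ (1-q)[Y']+q[U'].$$

*Proof.* Let $f$ be a polynomial of degree at most $\ell$ and put $M=\sup_{\mathcal R}|f|$. By Markov's inequality for polynomials, the derivatives of $f$ in $\alpha_1$ and $\alpha_2$ are bounded by $2\ell^2M$ on $\mathcal R$. This has two consequences. First, $|\partial_1^i\partial_2^jf|\le(4\ell^2)^{i+j}M$ on $\mathcal R$. Second, $|f|\ge M/2$ on an $\alpha$-square of side $1/(8\ell^2)$, so $M\le2^7\ell^4\,\mathbb E|f(U)|$.

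Define the linear functional
$$\Lambda f=\frac{1-q}{q}\big(\mathbb Ef(Y)-\mathbb Ef(Y')\big)+\mathbb Ef(U+E)-\mathbb Ef(U).$$
Taylor expansion at $0\in\mathcal R$ and at $U$ gives $|\Lambda f|\le2^{-7}\ell^{-4}M\le\mathbb E|f(U)|$. By the Hahn–Banach theorem, there is a function $h$ with $|h|\le1$ and $\Lambda f=\mathbb E[h(U)f(U)]$ for all such $f$. Since $\Lambda1=0$, the function $1+h$ is a probability density with respect to $[U]$. Let $U'$ have this density. ∎

For $s\ge1$, let $X_s$ be the two-valued random variable with mean $0$, variance $1$ and third moment $s$. Its values are the roots of $X^2=sX+1$. Thus $-1/s\le X_s\le2s$, its positive value is at least $s$, and $\mathbb EX_s^4=s^2+1$.

*Proof of Theorem 2.2.* For a large absolute constant $C_1$, set
$$m=\ell(n\mu^4)^{1/6},\qquad \nu=C_1\ell^{10}m^2,\qquad q=\nu/n.$$
We may assume $\nu\le1$, since otherwise the claim follows from $\mathsf{SOS}_D(W)\ge\lambda_1-\|L\|$. Then $\ell^5m$ is small and $n$ is large. The hypothesis $\mu\ge n^{-2/5}$ gives
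$$N^{-1/2}\le\mu\le(m/\ell)^4.\tag{3}$$

*The witness.* For $y\in\mathbb R^2$, put
$$v_i(y)=\frac1\ell\Big(\frac{y_1}{\mu}\,b_i+y_2\big(\sqrt Ne_i+\mathbf 1\big)\Big).$$
If $y\in\mathcal R$, then $0\le y_1\le y_2$, so $v_i(y)$ is entrywise non-negative. Also $\|b_i\|^2\le2N\mu^2$, so $\|v_i(y)\|\le6\sqrt N/\ell$. Take $g\sim\mathcal N(0,\Sigma)$, $\beta_i\sim\mathrm{Bernoulli}(q)$ and copies $U_i$ of $U$, all independent. Set
$$z=N^{-1/2}\Big(g+4m\mathbf 1+\sum_{i=1}^N\beta_i\,v_i(U_i)\Big),$$
and define $\tilde{\mathbb E}$ by (2).

*Feasibility.* Fix $S\subseteq[N]$ with $|S|\le D$ and apply Lemma 2.4. For $i\in S$, the term $\theta\gamma_ib_i+\beta_iv_i(U_i)$ equals $v_i(y^{(i)})$, where
$$y^{(i)}\sim(1-q)[Y]+q[U+Y],\qquad Y=(\ell\mu\theta\gamma,\,0),$$
and $\gamma$ is a standard Gaussian independent of $U$.

We now build a replacement for $Y$. Let $X$ and $X'$ be independent copies of $X_{1/m}$ and $X_{1/m^4}$. With $\tau=\theta/\sqrt{1+m^2}$, set
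$$u=\tau(X-mX'),\qquad\zeta=\tau(m^2X+mX'),\qquad Y'=\big(\ell\mu u,\ \ell\zeta/\sqrt N\big).$$
Direct calculation gives
$$\mathbb Eu=\mathbb Eu^3=\mathbb E\zeta=\mathbb Eu\zeta=0,\qquad\mathbb Eu^2=\theta^2,\qquad\mathbb Eu^4\lesssim m^{-4},\qquad\mathbb E\zeta^2\le m^2.$$
Almost surely, $|u|,|\zeta|\le4m^{-3}$ and $u+\zeta=\tau(1+m^2)X\ge-2m$.

So the $(i,j)$ moments of $Y$ and $Y'$ agree whenever $i+2j\le3$. Write $(a,b)=4\ell^2Y'$. By (3), $|a|,|b|\le16m/\ell\le1$. Hence $|a^ib^j|\le a^4+b^2$ whenever $i+2j\ge4$. The corresponding moments of $Y$ contribute $O(\ell^{12}\mu^4)$ to $\Delta(Y,Y')$. Therefore
$$\Delta(Y,Y')\lesssim\frac{\ell^{12}\mu^4}{m^4}+\frac{\ell^6m^2}{n}=\frac{2\ell^6m^2}{n},\qquad\Delta(Y,0)\lesssim\ell^6\mu^2\le m^8.$$
For large $C_1$, Lemma 2.5 applies with $E=Y$. Replace each $y^{(i)}$, $i\in S$, by an independent draw from $(1-q)[Y']+q[U']$, and call the resulting vector $z^S$. Then $z^S\equiv z$.

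Consider coordinate $i\in S$ of $\sqrt Nz^S$. It has the following contributions.

- The vector $g'$ contributes zero, and the offset contributes $4m$.
- The vector $\sum_j\chi_jb_j$ contributes at least $-2\ell^{3/2}\sqrt\mu\ge-m$.
- Every $v_j(y)$ with $y\in\mathcal R$ contributes a non-negative amount.
- At most $D$ terms remain, each of the form $v_j(Y')=ub_j+\zeta(e_j+\mathbf 1/\sqrt N)$ with $j\in S$. Together they contribute at least $-2m-8D\mu m^{-3}\ge-3m$.

Thus $z^S_i\ge0$, and $\tilde{\mathbb E}$ is feasible by Lemma 2.3.

*Objective value.* Let $\xi=|\|z\|-1|$. Then $\omega(z)\le8e^{4\xi}$. Since $\mathbb E\|z\|^2\ge1$, Jensen's inequality gives $\mathbb E\,\omega(z)^D\ge8^D$. Hence
$$\tilde{\mathbb E}[x^\top Lx]\le\mathbb E\big[e^{\ell\xi}\,\Phi(z)^\top L\Phi(z)\big].\tag{4}$$
Let $J=\sum_i\beta_i$ and $\xi_0=|\|g\|/\sqrt N-1|$, so that $\xi\le\xi_0+4m+6J/\ell$. We have $\mathbb E\|g\|^2=N$ and $\|\Sigma\|\le2N\mu$. By Gaussian concentration, $\xi_0$ has subgaussian norm $O(\sqrt\mu)$. In particular, $\mathbb Ee^{2\ell\xi_0}\lesssim1$.

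The event $J\ge1$ therefore contributes to (4) at most a constant times
$$\|L\|\,\mathbb E[e^{6J}-1]\le\|L\|\big(\exp(e^6\nu)-1\big)\lesssim\|L\|\nu.$$
On the event $J=0$, inequality (1) gives
$$\Phi(z)^\top L\Phi(z)\lesssim g^\top L'g/N+\|L\|(m^2+\xi_0^2).$$
Since $L'\succeq0$, we have $\mathbb E(g^\top L'g)^2\le3\langle L',\Sigma\rangle^2$. By Cauchy–Schwarz, this event contributes $O(\langle L',\Sigma\rangle/n+\|L\|m^2)$. Finally, $m^2\le\nu\lesssim D^{12}(n\mu^4)^{1/3}$. ∎

*Proof of Theorem 2.1.* Let $n^{3/4}\le d\le2n^{0.9}$ and $p=d/n$. Let the columns of $V\in\mathbb R^{n\times d}$ be the top $d$ eigenvectors of $W$, and let $P=VV^\top$. Let $\Theta$ be diagonal, with $\Theta_{ii}=\sqrt{p/P_{ii}}$ for $i<n$ and $\Theta_{nn}=0$. Let $F$ consist of the first $N$ rows of $p^{-1/2}\Theta V$, and put $\Sigma=FF^\top$. This matrix has unit diagonal.

By (F2), with high probability $\operatorname{off}(\Sigma)\le\mu:=C\log n/\sqrt d$ and $\Theta_{ii}=1+O(\mu)$ for $i<n$. For a unit vector $v$ in the range of $P$, we then have $\|\Theta v-v\|^2\lesssim\mu^2+P_{nn}\lesssim p$. Also $v^\top Lv\lesssim p^{2/3}$ by (F1). It follows that
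$$F^\top F=\frac1p\big(I+O(\sqrt p)\big),\qquad w^\top L'w\lesssim p^{2/3}\|w\|^2\quad\text{for all }w\in\operatorname{range}(F).\tag{5}$$
In particular, $\langle L',\Sigma\rangle\lesssim p^{2/3}n$. Take $d=\lceil n^{3/4}\log n\rceil$. Then $\mu\ge n^{-2/5}$, and both $p^{2/3}$ and $(n\mu^4)^{1/3}$ are $O(n^{-1/6}\log^{2/3}n)$. Theorem 2.2 and (F1) complete the proof. ∎

The offset $4m\mathbf 1$ plays the role of the all-ones correction in [BKW20]. Correcting moments by perturbing a spread-out density is a familiar device in statistical query lower bounds [DKS17]. There it is applied to the input distribution. Here the input is fixed, and it is applied to a distribution over candidate solutions.

## 3 A Better Polynomial-Time Certificate

**Theorem 3.1.** *There is a deterministic polynomial-time algorithm that certifies $\lambda^+(W)\le2-n^{-2/13}/(2\log n)$.*

As usual, we treat eigendecomposition and semidefinite programming as polynomial-time primitives. Since $12/1000<1/6-2/13$, Theorems 2.1 and 3.1 give our main result.

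**Corollary 3.2.** *With high probability, the output of this algorithm is strictly smaller than $\mathsf{SOS}_D(W)$ for every $2\le D\le n^{1/1000}$.*

Fix a target gap $\eta>0$. Let $d$ be the number of eigenvalues of $W$ that are at least $\lambda_1-2\eta$. Let $V\in\mathbb R^{n\times d}$ have the corresponding eigenvectors as columns, and let $u_1,\dots,u_n$ be its rows. Define
$$p=d/n,\qquad P=VV^\top,\qquad G=\big((\lambda_1+\eta)I-W\big)^{-1},$$
$$\pi=\max_iP_{ii},\qquad\sigma=\pi+\lceil\sqrt d\rceil\operatorname{off}(P),\qquad\psi=\Big\|\sum_{i\ne j}G_{ij}\,u_iu_i^\top\otimes u_ju_j^\top\Big\|.$$
Let $\phi$ be the least non-negative number for which
$$\phi\|r\|^2\|s\|^2+8p\sum_ir_i^2\langle u_i,s\rangle^2-\Big\|\sum_ir_i\langle u_i,s\rangle u_i\Big\|^2\tag{6}$$
is a sum of squares of bilinear forms in $(r,s)\in\mathbb R^n\times\mathbb R^d$. This is the value of a semidefinite program of size $nd$.

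The algorithm outputs $\lambda_1-\eta$ if $\sigma\le1/25$ and
$$64\eta^2(\mathbf 1^\top G\mathbf 1)\Big[\max_iG_{ii}\cdot\Big(\phi+\frac{8p\sigma}{\sqrt d}\Big)+\psi+2\sigma\operatorname{off}(G)\Big]<1.\tag{7}$$
Otherwise it outputs $\lambda_1$.

**Lemma 3.3.** *For every symmetric $W$, the output is at least $\lambda^+(W)$.*

*Proof.* Suppose that $\sigma\le1/25$ and that some unit vector $x\ge0$ has $x^\top Wx\ge\lambda_1-\eta$. We show that (7) fails.

We have $x^\top G^{-1}x\le2\eta$ and $\|Px\|^2\ge1/2$. Write $v=Px/\|Px\|=Vs$, where $\|s\|=1$. Let $B$ index the $\lceil\sqrt d\rceil$ coordinates of $v$ with largest absolute value. Then $\sum_{i\in B}v_i^2\le\|P_{BB}\|\le\sigma$, and so $v_i^2\le\sigma/\sqrt d$ for $i\notin B$.

Let $\bar v$ be $v$ with the coordinates in $B$ set to zero, and let $r=\bar v^2$. Then $\langle x,\bar v\rangle\ge1/\sqrt2-1/5\ge1/2$. We apply Cauchy–Schwarz first with the non-negative weights $x_i$, and then in the inner product given by $G$:
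$$\frac14\le\langle x,\bar v\rangle^2\le\langle x,\mathbf 1\rangle\langle x,r\rangle\le2\eta\sqrt{(\mathbf 1^\top G\mathbf 1)(r^\top Gr)}.\tag{8}$$

It remains to bound $r^\top Gr$ by the bracket in (7). Testing the matrix that defines $\psi$ on $s\otimes s$ gives $\sum_{i\ne j}G_{ij}v_i^2v_j^2\le\psi$. Deleting the coordinates in $B$ changes this sum by at most $2\sigma\operatorname{off}(G)$. This bounds the off-diagonal part.

For the diagonal part, note that $\|r\|^2=\sum_ir_iv_i^2=\langle s,\sum_ir_iv_iu_i\rangle$. Since (6) is non-negative,
$$\|r\|^4\le\phi\|r\|^2+8p\sum_{i\notin B}r_i^2v_i^2\le\Big(\phi+\frac{8p\sigma}{\sqrt d}\Big)\|r\|^2.$$
So $\|r\|^2\le\phi+8p\sigma/\sqrt d$, and (8) shows that (7) fails. ∎

**Lemma 3.4.** *Let $n^{-0.3}\le\eta\le n^{-0.1}$ and $W\sim\mathsf{GOE}(n)$. With high probability:*

*(a) $p\asymp\eta^{3/2}$, $\pi\lesssim p$, $\operatorname{off}(P)\lesssim\sqrt d\log n/n$, and $\sigma\lesssim p\log n$;*

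*(b) $\max_iG_{ii}\lesssim1$, $\mathbf 1^\top G\mathbf 1\lesssim n$, and $\operatorname{off}(G)\lesssim n^{-1/2}\eta^{-1/4}\log n$;*

*(c) $\psi\lesssim p\operatorname{off}(G)\log^2n$;*

*(d) $\phi\lesssim p\,n^{-1/2}\log^2n$.*

*Proof.* By (F1), $\lambda_1+\eta-\lambda_j\asymp\eta+(j/n)^{2/3}$ and $d\asymp\eta^{3/2}n$. Hence $\operatorname{Tr}G\lesssim n$ and $\|G\|_F^2\lesssim n\eta^{-1/2}$. Parts (a) and (b) now follow from (F2).

For the other two parts we use decoupling. If $\mathcal I$ is a uniformly random subset of $[n]$, then a sum over $i\ne j$ equals four times the expectation of the same sum over $i\in\mathcal I$, $j\notin\mathcal I$. So it suffices to bound expected norms for each fixed $\mathcal I$.

*Part (c).* Conjugate $W$ by a diagonal matrix of independent uniform signs $\epsilon_i$. This preserves the law of $W$. It leaves $\pi$, $\operatorname{off}(G)$ and the matrices $M_i=u_iu_i^\top$ unchanged, and it multiplies $G_{ij}$ by $\epsilon_i\epsilon_j$. Note that $\sum_iM_i^2\preceq\pi I$.

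Let $T_i=\sum_{j\notin\mathcal I}\epsilon_jG_{ij}M_j$ for $i\in\mathcal I$. Applying (F3) to the direct sum of the $T_i$ gives
$$\mathbb E_\epsilon\max_i\|T_i\|\lesssim\operatorname{off}(G)\sqrt{\pi\log n}.$$
Next, $\sum_{i\in\mathcal I}(M_i\otimes T_i)^2\preceq\pi\max_i\|T_i\|^2\,I$. Applying (F3) to the signs in $\mathcal I$ gives
$$\mathbb E_\epsilon\Big\|\sum_{i\in\mathcal I}\epsilon_iM_i\otimes T_i\Big\|\lesssim\pi\operatorname{off}(G)\log n.$$
Markov's inequality proves (c).

*Part (d).* Condition on the eigenvalues, so that $\sqrt n\le d=o(n)$. We may write $V=AR^{-1}$, where $A\in\mathbb R^{n\times d}$ has independent standard Gaussian rows $a_i$ and $R=(A^\top A)^{1/2}$. With high probability, $R^2\succeq(n/2)I$ and $\max_i\|a_i\|^2\le2d$.

Put $Z_i=a_ia_i^\top-I$. Let $H$ be the symmetric $nd\times nd$ matrix whose $(i,j)$ block is $Z_jZ_i$ for $i\ne j$ and zero for $i=j$. The order of the two factors matters. With $s'=R^{-1}s$ and $v_i=\langle u_i,s\rangle=\langle a_i,s'\rangle$, we have
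$$\begin{aligned}
\Big\|\sum_ir_iv_iu_i\Big\|^2&\le\frac4n\Big(\Big\|\sum_ir_iZ_is'\Big\|^2+n\|r\|^2\|s'\|^2\Big)\\
&=\frac4n\Big(\sum_ir_i^2(\|a_i\|^2-2)v_i^2+(r\otimes s')^\top H(r\otimes s')+(n+1)\|r\|^2\|s'\|^2\Big)\\
&\le8p\sum_ir_i^2v_i^2+\frac{8(\|H\|+n+1)}{n^2}\|r\|^2\|s\|^2.
\end{aligned}$$
In each inequality, the two sides differ by a sum of squares of bilinear forms. Thus $\phi\le8(\|H\|+n+1)/n^2$. By Markov's inequality, it suffices to prove $\mathbb E\|H\|\lesssim d\sqrt n\log n$.

Fix $\mathcal I$ and let $H_i=[Z_jZ_i]_{j\notin\mathcal I}$, for $i\in\mathcal I$, be the block rows of the decoupled matrix. The squared norm of that matrix is $\|\sum_{i\in\mathcal I}H_i^\top H_i\|$. Given $(a_j)_{j\notin\mathcal I}$, the summands are independent. We bound the two terms in (F3).

For any fixed matrix $M$, Wick's formula gives $\mathbb E[Z_iMZ_i]=\operatorname{Tr}(M)I+M^\top$. So the conditional mean of $H_i^\top H_i$ has $(j,k)$ block $\Gamma_{jk}I+Z_kZ_j$, where $\Gamma_{jk}=\operatorname{Tr}(Z_jZ_k)$. For a block vector $w=(w_j)$, put $X_{abc}=\sum_j(Z_j)_{ab}(w_j)_c$. The quadratic form of the conditional mean at $w$ is
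$$\sum_{a,b,c}X_{abc}^2+\sum_{a,b,c}X_{abc}X_{cba}\le2\sum_{a,b,c}X_{abc}^2\le2\|\Gamma\|\|w\|^2.$$
Here $\Gamma$ is the Gram matrix of the independent centered vectors $\operatorname{vec}(Z_j)$. Their covariance has norm $2$, and $\mathbb E\max_j\|Z_j\|_F^2\lesssim d^2$. By (F3),
$$\mathbb E\|\Gamma\|\lesssim n+d^2\log n\lesssim d^2\log n.\tag{9}$$

Next, let $\alpha=\max_i\|a_i\|^2$ and $\beta=\max_{i\ne j}\langle a_i,a_j\rangle^2$. Using $Z_i^2\preceq\alpha a_ia_i^\top+I$ and $Z_ja_i=\langle a_i,a_j\rangle a_j-a_i$, we get
$$\|H_i\|^2=\Big\|\sum_{j\notin\mathcal I}Z_jZ_i^2Z_j\Big\|\le2\alpha\big(\beta\|A\|^2+n\alpha\big)+\alpha\|A\|^2+n.$$
The $L^3$ norms of $\alpha$, $\beta$ and $\|A\|^2$ are $O(d)$, $O(d\log n)$ and $O(n)$. By Hölder's inequality, $\mathbb E\max_i\|H_i\|^2\lesssim nd^2\log n$. Now (F3) and (9) give $\mathbb E\|\sum_iH_i^\top H_i\|\lesssim nd^2\log^2n$, as required. ∎

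*Proof of Theorem 3.1.* Take $\eta=n^{-2/13}/\log n$. By Lemma 3.4, with high probability $\sigma=o(1)$ and the bracket in (7) is $O(\eta^{5/4}n^{-1/2}\log^3n)$. The left side of (7) is then
$$O\big(\eta^{13/4}n^{1/2}\log^3n\big)=O\big(\log^{-1/4}n\big).$$
So the output is $\lambda_1-\eta$, which is at most $2-\eta/2$ by (F1). Lemma 3.3 gives validity on every input. ∎

The proof of part (c) adapts an argument of Ge and Ma [GM15]. The need to treat a few large coordinates separately when $d\gg\sqrt n$ also appears in work on certifying Euclidean sections [GHR24]. The scale in part (d) corresponds to the threshold for sparse singular value certificates found in [DHPT25] by a different argument.

## 4 A Gap of Constant Size

We now forbid one interval of positive values. Fix $\varepsilon\in(0,1)$ and let
$$k(t)=t\,(t-\varepsilon n^{-1/2})(t-n^{-1/5}).$$
The constraints $k(x_i)\ge0$ say that each coordinate lies in $[0,\varepsilon n^{-1/2}]\cup[n^{-1/5},\infty)$. They describe non-negative vectors that are sparse up to small entries.

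**Theorem 4.1.** *Consider maximizing $x^\top Wx$ subject to $\|x\|^2=1$ and $k(x_i)\ge0$ for all $i$, where $W\sim\mathsf{GOE}(n)$.*

*(a) A polynomial-time algorithm certifies that the maximum is at most $5\varepsilon$.*

*(b) Let $D=\lfloor n^{1/1000}\rfloor$. With high probability, degree-$D$ SOS cannot refute these constraints together with $x^\top Wx\ge2-\varepsilon$. Precisely, there is a linear functional $\tilde{\mathbb E}$ on polynomials of degree at most $D$ with $\tilde{\mathbb E}[1]=1$ that vanishes on multiples of $\|x\|^2-1$, and is non-negative on every product of a square with any of the polynomials $k(x_i)$ and $x^\top Wx-2+\varepsilon$.*

*Proof.* (a) A feasible vector is the sum of its small coordinates, which have norm at most $\varepsilon$, and its large coordinates, of which there are at most $n^{2/5}$. So its value is at most $2\varepsilon\|W\|+n^{2/5}\max_{i,j}|W_{ij}|$. With high probability this is $4\varepsilon+o(1)$.

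(b) Take $F$ and $\Sigma$ from the proof of Theorem 2.1 with $d=\lceil n^{0.9}\rceil$, so that $\mu=n^{-0.45+o(1)}$. Set
$$T=2n^{0.3},\qquad\Xi=n^{0.44},\qquad q=1/n,\qquad\kappa=1/\log n.$$
With $g$, $\beta_i$ and $U_i$ as before, define $\tilde{\mathbb E}$ by (2) from
$$z=(1-\kappa)N^{-1/2}\Big(g+\kappa^2\mathbf 1+\sum_{i=1}^N\beta_i(T+\Xi U_{i,1})\,b_i\Big).$$
Fix $S\subseteq[N]$ with $|S|\le D$. By Lemma 2.3, it suffices to find $z^S\equiv z$ such that $\Phi(z^S)$ almost surely satisfies the objective constraint and the constraints indexed by $S\cup\{n\}$. We apply Lemma 2.4 and then make three replacements.

*Coordinates in $S$.* Let $E=(\theta\gamma/\Xi,0)$ and $E'=(\theta X_T/\Xi,0)$. Their moments agree through degree two, and $\ell^2T/\Xi=o(1)$. Hence
$$\Delta(E,E')\lesssim\ell^6T/\Xi^3\lesssim n^{-1.014}=o(q\ell^{-4}),\qquad\Delta(E,0)\lesssim\ell^4/\Xi^2=o(\ell^{-4}).$$
By the binomial theorem, translating both arguments by $w$ multiplies $\Delta$ by at most $\exp(4\ell^2\|w\|_1)$. So Lemma 2.5 applies to $Y=E-(T/\Xi,0)$ and $Y'=E'-(T/\Xi,0)$.

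The coefficient $\theta\gamma_i+\beta_i(T+\Xi U_{i,1})$ has the law of $T+\Xi y_1$ for $y\sim(1-q)[Y]+q[U+E]$. For each $i\in S$, we may therefore replace it by an equivalent variable with values in $[-1/T,0]\cup[\theta T,2\Xi]$.

*Coordinates outside $S$.* Replace the $M=N-|S|$ remaining indicators $\beta_i$ by the indicator vector of a random set. This set equals a given $A$ with $|A|\le\ell$ with probability
$$\sum_{j=0}^{\ell-|A|}(-1)^j\binom{M-|A|}{j}q^{|A|+j}.$$
These numbers are non-negative, because $Mq\le1$ makes the terms non-increasing in absolute value. By Möbius inversion they sum to one, and the random set contains any given $A$ with $|A|\le\ell$ with probability $q^{|A|}$. So moments through degree $\ell$ are preserved, and at most $\ell$ of these indicators are nonzero.

*The remaining Gaussian.* We have $g'=F\gamma''$, where $\gamma''$ is standard Gaussian on a subspace of dimension $d'=d-|S|$. Keep the direction of $\gamma''$, and replace its squared norm by a draw from the $\ell$-node Gauss quadrature rule for $\chi^2_{d'}$. This preserves moments through degree $\ell$.

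The nodes are the eigenvalues of a tridiagonal matrix with diagonal entries $d'+4j$ and off-diagonal entries $\sqrt{2j(d'+2j-2)}$, for $j<\ell$. They are therefore $d+O(\sqrt{d\ell})$. By (5), we now have $\|g'\|/\sqrt N=1\pm n^{-\Omega(1)}$ almost surely.

After these replacements,
$$z^S=(1-\kappa)N^{-1/2}\Big(g'+\kappa^2\mathbf 1+\sum_ic_ib_i\Big).$$
At most $2\ell$ coefficients $c_i$ are nonzero, and all are $O(\Xi)$. For $i\in S$, either $|c_i|\le n^{-\Omega(1)}$ or $c_i\ge(1-o(1))T$. Since $\ell\Xi\mu\le n^{-\Omega(1)}$, coordinate $i\in S$ of the bracket is $\kappa^2+c_i\pm n^{-\Omega(1)}$. For the same reason, $\|z^S\|=1-\kappa+O(\kappa^2)$.

Let $x=\Phi(z^S)$. For $i\in S$ we have $x_i=(1+o(1))z_i^S$. This is either $(1+o(1))\kappa^2n^{-1/2}$ or at least $(2-o(1))n^{-1/5}$, so $k(x_i)\ge0$. Also $x_n\asymp\kappa^2$, so $k(x_n)\ge0$. Finally, $x$ is within $o(1)$ of $(g'/\sqrt N,0)$, and $g'$ lies in the range of $F$. By (5) and (F1), $x^\top Wx=2-o(1)$. ∎

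## 5 Evidence for Optimality of the Exponent

We follow the planting argument of [BKW19, BKW20], with parameters that vanish as $n\to\infty$. Let $n^{-1/2}\le\rho\le1/2$ and $d=\lceil\rho^{3/2}n\rceil$. Consider two distributions of $A\in\mathbb R^{n\times d}$.

- Under $\mathbb Q$, the entries of $A$ are independent standard Gaussians.
- Under $\mathbb P$, draw independently $A_0\sim\mathbb Q$, a uniform unit vector $s\in\mathbb R^d$, a vector $\beta$ of $n$ independent $\mathrm{Bernoulli}(\rho)$ entries, and $g\sim\mathcal N(0,I_n)$. Set $y=(\beta-\rho\mathbf 1)/\sqrt\rho+\sqrt\rho\,g$ and $A=ys^\top+A_0(I-ss^\top)$.

**Theorem 5.1.** *There are absolute constants $C,c>0$ such that the following hold.*

*(a) An algorithm that certifies $\lambda^+(W)\le2-C\rho$ yields a test between $\mathbb P$ and $\mathbb Q$ with error probability $o(1)$, at polynomial additional cost.*

*(b) Every polynomial $f$ of degree at most $c\rho^{13/2}n$ satisfies $\mathbb E_{\mathbb P}f\le2(\mathbb E_{\mathbb Q}f^2)^{1/2}$.*

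*Proof.* (a) Give $W$ the eigenvalues of an independent GOE matrix. Choose its top $d$ eigenvectors as a uniformly random orthonormal basis of the column span of $A$, and the others as one of its orthogonal complement. Under $\mathbb Q$, this $W$ has law $\mathsf{GOE}(n)$.

Under $\mathbb P$, the span contains $y=As$, and $\beta-\sqrt\rho\,y=\rho(\mathbf 1-g)$. So with high probability the non-negative unit vector $\beta/\|\beta\|$ has squared distance $O(\rho)$ from the span. By (F1), $\lambda^+(W)\ge\lambda_d-O(\rho)\ge2-O(\rho)$. For large $C$, comparing the certificate with $2-C\rho$ is the required test.

(b) This is the standard calculation for a planted vector in a subspace [MW21]. Let $h_j$ be the orthonormal Hermite polynomials, and put $\hat h_j=\mathbb Eh_j(y_1)$. The maximum of $(\mathbb E_{\mathbb P}f)^2/\mathbb E_{\mathbb Q}f^2$ over polynomials of degree at most $D$ is
$$\sum_{k\le D}\mathbb E\langle s,s'\rangle^k\sum_{\alpha\in\mathbb N^n,\ |\alpha|=k}\ \prod_i\hat h_{\alpha_i}^2,$$
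where $s'$ is an independent copy of $s$.

We have $\hat h_1=\hat h_2=0$. The Gaussian part of $y_1$ multiplies the $j$th Hermite moment of the standardized Bernoulli variable by $(1-\rho)^{j/2}$. The Hermite recurrence gives $|h_j(t)|\le(1+|t|)^j$. Hence $|\hat h_j|\le3^j\rho^{1-j/2}$ for $j\ge3$.

A contributing $\alpha$ has $m\le k/3$ nonzero entries. For $1\le k\le n\rho^2$, the inner sum is therefore at most
$$\sum_{1\le m\le k/3}\binom nm\binom{k-1}{m-1}9^k\rho^{2m-k}\le\Big(\frac{18}{\rho}\Big)^k\Big(\frac{3en\rho^2}{k}\Big)^{k/3}.$$
Since $|\mathbb E\langle s,s'\rangle^k|\le(k/d)^{k/2}$, the $k$th term is at most $\big(C'k/(\rho^{13/2}n)\big)^{k/6}$ for an absolute constant $C'$. If $D\le c\rho^{13/2}n$ with $c$ small, the total is at most $2$. ∎

Take $\rho=n^{-2/13+\delta}$ for a small fixed $\delta>0$. A certificate with gap $C\rho$ would then solve a testing problem on which polynomials of degree $cn^{13\delta/2}$ fail. The low-degree heuristic [KWB19] predicts that this takes time $\exp(n^{\Omega(1)})$. This is evidence, not a proof, that the exponent in Theorem 3.1 is optimal.

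## 6 Finite-Size Effects

The same estimates determine the rate at which the basic SDP approaches $2$, and show that degree four improves on it. (The first correction for the SDP relaxation over the hypercube was recently determined in [ORS26].)

**Proposition 6.1.** *For $W\sim\mathsf{GOE}(n)$, with high probability,*
$$\frac{n^{-2/7}}{\log n}\le2-\mathsf{SDP}(W)\le n^{-2/7}\log n,\qquad 2-\mathsf{SOS}_4(W)\ge\frac{n^{-1/5}}{\log n}.$$

*Proof.* For the upper bound we use the witness $(1-\alpha)P/d+\alpha\mathbf 1\mathbf 1^\top/n$ of [BKW20], where $P$ projects onto the top $d$ eigenvectors. By (F2), it is feasible for $\alpha=C\log n/\sqrt d$. Its value is $2-O(\alpha+(d/n)^{2/3})$. Take $d=\lceil n^{4/7}\log n\rceil$.

For the two lower bounds we use the notation of Section 3. Suppose a feasible $X$ has $\langle W,X\rangle\ge\lambda_1-\eta$. Then $\mathbf 1^\top X\mathbf 1\le(\mathbf 1^\top G\mathbf 1)\langle X,G^{-1}\rangle\lesssim\eta n$, and so
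$$\frac12\le\langle X,P\rangle\le\pi+\operatorname{off}(P)\,\mathbf 1^\top X\mathbf 1\lesssim p+\eta^{7/4}n^{1/2}\log n.$$
This fails for $\eta=2n^{-2/7}/\log n$.

Next suppose a degree-four pseudoexpectation has value at least $\lambda_1-\eta$, and put $v=Px$. Since $\tilde{\mathbb E}\sum_ix_i(a-v_i)^2\ge0$ for all real $a$, the argument for (8) gives
$$1\lesssim\eta^2n\,\tilde{\mathbb E}\big[(v^2)^\top Gv^2\big]\lesssim\eta^2n\Big(\tilde{\mathbb E}\sum_iv_i^4+\psi\Big).$$
Write $v=As'$ as in the proof of Lemma 3.4. Then $v_i^2=\langle Z_i,s's'^\top\rangle+\|s'\|^2$, which gives the sum-of-squares inequality $\sum_iv_i^4\le2(\|\Gamma\|+n)\|s'\|^4$. By (9), with high probability $\tilde{\mathbb E}\sum_iv_i^4\lesssim p^2\log^2n$. Hence
$$1\lesssim\eta^5n\log^2n+\eta^{13/4}n^{1/2}\log^3n.$$
This fails for $\eta=2n^{-1/5}/\log n$. In both cases, (F1) converts the gap from $\lambda_1$ into the stated gap from $2$. ∎

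Up to factors $n^{o(1)}$, the distances below $2$ are as follows.

| Certificate | Gap below $2$ |
|---|---|
| $\mathsf{SDP}$ | $n^{-2/7}$ |
| $\mathsf{SOS}_D$ for $4\le D\le n^{o(1)}$ | between $n^{-1/5}$ and $n^{-1/6}$ |
| Algorithm of Theorem 3.1 | $n^{-2/13}$ |
| Limit for polynomial time, as predicted by low degree | $n^{-2/13}$ |

These rates are slow. At $n=150$, the size of the experiments in [BKW20], $n^{-2/7}\approx0.24$ is of the same order as the true gap $2-\sqrt2\approx0.59$. This is consistent with the apparent tightness observed there.

**Question 6.2.** What is the exact exponent for $\mathsf{SOS}_D$ at large constant degree? For $\lambda^+$ itself, does SOS reach the exponent $2/13$ once the objective is imposed as a constraint?
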